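\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb,mathrsfs,dsfont,enumitem,hyperref}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[subsection]
\newtheorem{Construction}[Definition]{Construction}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Definition]{Remark}
\theoremstyle{plain}
\newcommand{\thistheoremname}{}
\newtheorem*{genericthm*}{\thistheoremname}
\newenvironment{namedthm*}[1]
  {\renewcommand{\thistheoremname}{#1}\begin{genericthm*}}
  {\end{genericthm*}}

\newcommand{\kk}{\mathds{k}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fH}{\mathfrak{H}}
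\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\Lin}{\mathbf{Lin}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Fun}{\mathbf{Fun}}
\newcommand{\Mod}{\mathbf{Mod}}
\newcommand{\Bimod}{\mathbf{Bimod}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\rB}{\mathrm{B}}

\title{Separability and Morita Connectedness of Fusion $n$-Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
D\'ecoppet proved that every fusion 2-category is separable by showing that it is Morita equivalent to a connected one. We prove separability in all dimensions. Over any field of characteristic zero and for every $n$, we show that every fusion $n$-category is separable and fully dualizable, that its Drinfeld center is finite semisimple, and, for $n\geq 2$, that each of its rigid algebras is separable. Our definition of a fusion $n$-category follows that of Douglas and Reutter and contains no separability hypothesis. The main tool is a descent theorem for semisimplicity. Morita connectedness, on the other hand, does not persist: we construct a fusion 3-category that is not Morita equivalent to any connected one.
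\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

In characteristic zero, the Drinfeld center of a fusion 1-category is semisimple. M\"uger proved this under the assumption that the global dimension is non-zero \cite{Mu}, and Etingof, Nikshych, and Ostrik showed that the assumption always holds \cite{ENO1}. Douglas, Schommer-Pries, and Snyder identified semisimplicity of the center with a property that they called separability, and separability with full dualizability \cite{DSPS}. Through the cobordism hypothesis \cite{L}, every fusion 1-category in characteristic zero thus determines a framed fully extended 3-dimensional field theory.

Douglas and Reutter defined fusion 2-categories and asked whether the same is true of them \cite{DR}. In \cite{D9}, D\'ecoppet proved that, over an algebraically closed field of characteristic zero, every fusion 2-category is Morita equivalent to a connected one. He deduced that its rigid algebras are separable, that it is itself separable, and that its center is finite semisimple. Full dualizability followed in \cite{D10}, over any field of characteristic zero, and Morita connectedness was extended to such fields by D\'ecoppet and Sanford \cite{DS}. These results underlie the classification of fusion 2-categories in \cite{DHJ}.

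For larger $n$, fusion $n$-categories were introduced by Johnson-Freyd \cite{JF} and developed by Kong and Zheng \cite{KZ2}, using the higher condensations of Gaiotto and Johnson-Freyd \cite{GJF}. In these works separability is part of the definition, and some properties of colimits of higher categories are assumed. This leaves open whether separability is automatic, as it is for $n=1$ and $n=2$. We prove that it is, for every $n$. We do not use the assumptions of \cite{GJF}.

\subsection*{Separability in Dimensions One and Two}
\addcontentsline{toc}{subsection}{Separability in Dimensions One and Two}

The 1-categorical results above have the following consequence, recalled as theorem \ref{thm:input} below: an algebra in a multifusion 1-category is separable as soon as its modules form a semisimple 1-category. The proof of 2-categorical separability in \cite{D9} reduces to this setting through structure theory. Using Deligne's theorem \cite{De} and the existence of minimal non-degenerate extensions \cite{JFR}, a fusion 2-category is replaced by the product of an invertible one and a strongly fusion one. The latter is described by group-theoretic data \cite{JFY}, and is shown to be Morita equivalent to a connected fusion 2-category. Rigid algebras in a connected fusion 2-category are multifusion 1-categories with extra structure, and so the 1-categorical theory applies.

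\subsection*{Separability and Morita Connectedness in Higher Dimensions}
\addcontentsline{toc}{subsection}{Separability and Morita Connectedness in Higher Dimensions}

Let $\kk$ be any field of characteristic zero. We call a linear $n$-category finite semisimple if its $\Hom$-$(n-1)$-categories are finite semisimple, its morphisms have adjoints, it has finitely many connected components, and it is complete under condensation. Definition \ref{def:fss} makes this precise. A multifusion $n$-category is a rigid monoidal finite semisimple $n$-category, and it is fusion if its unit is simple. For $n=1,2$ these are the usual notions. Our first result says that the class of finite semisimple higher categories is closed under the operation of forming their higher category.

\begin{namedthm*}{Theorems \ref{thm:main} and \ref{thm:duals}}
For every $n\geq 1$, the finite semisimple $n$-categories form a finite semisimple $(n+1)$-category $\bS_n$. It is symmetric monoidal, and all of its objects are fully dualizable.
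\end{namedthm*}

\noindent The next two theorems extend theorem 5.1.1 and corollaries 5.2.3 and 5.3.1 of \cite{D9}, together with the characteristic zero dualizability theorem of \cite{D10}, from $n=2$ to all $n$.

\begin{namedthm*}{Theorem \ref{thm:rigid}}
For every $n\geq 2$, every rigid algebra in a monoidal finite semisimple $n$-category is separable, and its modules and bimodules form finite semisimple $n$-categories.
\end{namedthm*}

\begin{namedthm*}{Theorem \ref{thm:fusion}}
For every $n\geq 1$, every multifusion $n$-category is separable and fully dualizable. Its Drinfeld center is a braided multifusion $n$-category, and is invariant under Morita equivalence.
\end{namedthm*}

\noindent The hypothesis on the characteristic is necessary already for $n=1$, as $\mathbf{Vect}_{\mathbb{Z}/p}$ is not separable in characteristic $p$.

All of these results come from theorem \ref{thm:descent}: for $n\geq 2$, semisimplicity descends along a conservative right adjoint whose source has adjoints and is locally complete. This statement reduces to $n=2$ by passing to $\Hom$-categories. There, we apply theorem \ref{thm:input} to the endomorphisms of a free object, in the same way as one shows that the dual of a fusion 1-category is semisimple \cite{ENO1,DSPS}. No classification is involved. In particular, we obtain a proof of separability for $n=2$ that does not depend on \cite{De}, \cite{JFR}, or \cite{JFY}. The use of condensations to control dualizability is due to \cite{GJF} and \cite{JF}.

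A new method is needed, because the theorem from which separability is derived in \cite{D9} fails one dimension higher.

\begin{namedthm*}{Theorem \ref{thm:counter}}
Over an algebraically closed field of characteristic zero, there is a fusion 3-category that is not Morita equivalent to any connected fusion 3-category.
\end{namedthm*}

\noindent The example has two components, one of which is a Witt class of order two. It is built by the obstruction-theoretic method of \cite{ENO2}. Graded fusion 3-categories involving Witt classes have been considered by Bhardwaj, D\'ecoppet, Sch\"afer-Nameki, and Yu \cite{BDSY}, and the space of Witt classes is studied in \cite{DHJ}. We do not decide whether Morita connectedness holds for any $n\geq 4$.

\subsection*{Outline}
\addcontentsline{toc}{subsection}{Outline}

Section \ref{sec:prelim} sets up linear $n$-categories and defines the finite semisimple ones. In section \ref{sec:descent}, we construct adjoints and prove the descent theorem. Section \ref{sec:S} studies the $(n+1)$-category $\bS_n$, and section \ref{sec:separable} derives the separability theorems. The counterexample is constructed in section \ref{sec:counter}.

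\section{Preliminaries}\label{sec:prelim}

Throughout, $\kk$ is a field of characteristic zero. It is assumed to be algebraically closed only in section \ref{sec:counter}.

\subsection{Linear $n$-Categories}

Let $\Lin_0$ be the 1-category of $\kk$-vector spaces, and let $\Lin_n$ be the $\infty$-category of small $\infty$-categories enriched in $\Lin_{n-1}$, in the sense of \cite{GH}. Its objects are the \emph{linear $n$-categories}. For $n=1,2$, we identify them as usual with linear categories and linear bicategories. The $\infty$-category $\Lin_n$ is presentably symmetric monoidal. We write $\otimes$ for its tensor product, $\rB^n\kk$ for its unit, and $\Fun(\fX,\fY)$ for its internal $\Hom$. In particular, $\Lin_n$ is a large linear $(n+1)$-category. Functors between linear $n$-categories, and adjunctions between them, are linear unless we say otherwise.

We write $\fX(x,y)$ for the $\Hom$-$(n-1)$-categories of $\fX$, and $\fX^{op}$ for the result of reversing its 1-morphisms. A monoidal linear $n$-category is an algebra $\fC$ in $\Lin_n$. We denote its product by $\Box$ and its delooping by $\rB\fC$. We say that $\fX$ \emph{has adjoints} if every $j$-morphism with $1\leq j<n$ has a left and a right adjoint in the appropriate homotopy 2-category. A functor is \emph{top-conservative} if it reflects the invertibility of $n$-morphisms. An object or a morphism is \emph{zero} if its iterated identity $n$-morphism is zero.

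We use the following standard facts about enriched $\infty$-categories, for which we refer to \cite{GH,Hin,He1,He2,He3,RV}. For (E2), see in particular theorem 5.84 of \cite{He2} and theorem 3.44 of \cite{He3}.

\begin{enumerate}[label=(E\arabic*)]
\item The $\Hom$-objects of a limit in $\Lin_n$ are the limits of the $\Hom$-objects. A morphism in a limit is invertible if its projections are.

\item For functors $F,G:\fX\to\fY$, the $\Hom$-object from $F$ to $G$ is naturally equivalent to
$$\Tot_p\ \lim_{(x_0,\dots,x_p)}\Fun\big(\fX(x_0,x_1)\otimes\dots\otimes\fX(x_{p-1},x_p),\ \fY(Fx_0,Gx_p)\big),$$
where the inner limit is over the space of tuples of objects, and the outer cofaces are given by the actions of $F$ and $G$. A $j$-morphism of $\Fun(\fX,\fY)$ is invertible if its components at all objects of $\fX$ are.

\item The Yoneda lemma holds, and $F:\fX\to\fY$ has a right adjoint if every $\fY(F-,y)$ is representable. If $i:\fX\to\fX'$ is fully faithful, then restriction of $\Lin_{n-1}$-valued functors has the fully faithful right adjoint
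$$F\mapsto\big(x'\mapsto \Hom(\fX'(x',i-),F)\big).$$
A tensor $K\odot y$ is an object corepresenting $\Fun(K,\fY(y,-))$. If $\fY$ has tensors by all the $\fX(g,x)$, then evaluation $\ev_g:\Fun(\fX,\fY)\to\fY$ has the left adjoint $y\mapsto\fX(g,-)\odot y$.

\item A monad $T$ on $\fC$ has an Eilenberg--Moore object $\fC^T$, and this construction commutes with $\Fun(\fX,-)$. The forgetful functor $\fC^T\to\fC$ is conservative and has a left adjoint, and
$$\fC^T(M,N)\simeq\Tot_p\,\fC(T^pM,N).$$
Modules over a monoidal linear $n$-category $\fC$ are functors $\rB\fC\to\Lin_n$.

\item Enrichment can be transported along lax symmetric monoidal functors, compatibly with adjunctions. A closed symmetric monoidal $\infty$-category is symmetric monoidal as a category enriched in itself.
\end{enumerate}

\subsection{Condensations}

The first of the following two notions is due to \cite{GJF}.

\begin{Definition}
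Let $x$ and $y$ be objects of a linear $n$-category, and let $f:y\to x$ be a 1-morphism.
\begin{enumerate}
\item For $n=1$, we say that $y$ \emph{condenses onto} $x$ if $x$ is a retract of $y$. For $n\geq 2$, we say so if there are 1-morphisms $p:y\to x$ and $i:x\to y$ such that $p\circ i$ condenses onto $\Id_x$ in $\End(x)$.
\item For $n=1$, we call $f$ \emph{dominant} if it has a section. For $n\geq 2$, we do so if $f$ has a right adjoint $f^R$ and the counit $f\circ f^R\to \Id_x$ is dominant in $\End(x)$.
\end{enumerate}
For $n\geq 2$, a \emph{generator} is an object that condenses onto every object.
\end{Definition}

By induction on $n$, condensations are preserved by functors and by passage to $\fX^{op}$, condensing is transitive, and the source of a dominant 1-morphism condenses onto its target. Moreover, a zero object condenses only onto zero objects.

\begin{Lemma}\label{lem:factor}
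In a linear $n$-category with adjoints, if $f\circ h$ is dominant, then so is $f$.
\end{Lemma}
\begin{proof}
This is clear for $n=1$. For $n\geq 2$, the counit of $f\circ h$ factors through the counit of $f$, so the claim follows by induction.
\end{proof}

\begin{Lemma}\label{lem:invert}
Let $\fA$ and $\fB$ be linear $n$-categories with $n\geq 1$, and suppose that $F$ condenses onto $G$ in $\Fun(\fA,\fB)$. If $\theta$ is an $n$-morphism of $\fA$ with $F(\theta)$ invertible, then $G(\theta)$ is invertible.
\end{Lemma}
\begin{proof}
For $n=1$, the arrow $G(\theta)$ is a retract of $F(\theta)$. Let $n\geq 2$, and suppose that $\theta$ lies in $\fA(a,a')$. Choose $p:F\to G$ and $i:G\to F$ such that $p\circ i$ condenses onto $\Id_G$, and consider the functor
$$\Phi:\End(G)\to\Fun\big(\fA(a,a'),\fB(Ga,Ga')\big),\qquad \tau\mapsto\tau_{a'}\circ G(-).$$
By naturality of $i$, we have $\Phi(p\circ i)\simeq p_{a'}\circ F(-)\circ i_a$, and this functor inverts $\theta$. It condenses onto $\Phi(\Id_G)=G(-)$, which therefore inverts $\theta$ by induction.
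\end{proof}

\subsection{Finite Semisimple $n$-Categories}

A linear 1-category is \emph{complete} if it has finite direct sums and its idempotents split. It is \emph{finite semisimple} if it is semisimple, with finite dimensional $\Hom$-spaces and finitely many simple objects. We proceed by induction.

\begin{Definition}\label{def:fss}
Let $n\geq 2$.
\begin{enumerate}
\item A linear $n$-category is \emph{locally finite semisimple} if its $\Hom$-$(n-1)$-categories are finite semisimple. It is \emph{finite presemisimple} if, in addition, it has adjoints and a generator.
\item A \emph{dense inclusion} is a fully faithful functor $\fX\to\fX'$ between finite presemisimple $n$-categories whose image contains a generator of $\fX'$.
\item A linear $n$-category $\fY$ is \emph{complete} if its $\Hom$-$(n-1)$-categories are complete and restriction $\Fun(\fX',\fY)\to\Fun(\fX,\fY)$ is an equivalence for every dense inclusion $\fX\to\fX'$.
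\item A linear $n$-category is \emph{finite semisimple} if it is finite presemisimple and complete.
\end{enumerate}
\end{Definition}

For $n=1$, we take finite presemisimple to mean finite semisimple, and dense inclusion to mean equivalence. We write $\bS_n$ for the full sub-$(n+1)$-category of $\Lin_n$ on the finite semisimple $n$-categories, and $\bS_0$ for the 1-category of finite dimensional vector spaces. All of the above conditions are invariant under $\fX\mapsto\fX^{op}$.

For $n\geq 2$, an object $x$ of a locally finite semisimple $n$-category is \emph{simple} if $\Id_x$ is simple. A finite semisimple $n$-category is \emph{connected} if it has a simple generator.

\begin{Definition}
A \emph{multifusion $n$-category} is a monoidal finite semisimple $n$-category $\fC$ whose objects have left and right duals. It is a \emph{fusion $n$-category} if its unit is simple.
\end{Definition}

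\noindent Thus $\fC$ is multifusion exactly when $\rB\fC$ is finite presemisimple.

\begin{Lemma}\label{lem:closure}
Complete $n$-categories are closed under limits, and under $\Fun(\fA,-)$ for every linear $n$-category $\fA$.
\end{Lemma}
\begin{proof}
For $n=1$, this holds because linear functors preserve direct sums and splittings of idempotents. For $n\geq 2$, the condition on dense inclusions is preserved by both operations. The condition on $\Hom$-categories follows by induction from (E1) and (E2).
\end{proof}

The next statement is the categorical Schur lemma of \cite{DR} and \cite{JF}.

\begin{Lemma}\label{lem:schur}
In a finite presemisimple $n$-category, a non-zero 1-morphism $f:y\to x$ with $x$ simple is dominant.
\end{Lemma}
\begin{proof}
The case $n=1$ is clear. For $n\geq 2$, the triangle identity shows that the counit $f\circ f^R\to\Id_x$ is non-zero. As $\Id_x$ is simple, the counit is dominant by induction.
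\end{proof}

\begin{Remark}
The existence of a generator is our way of asking for finitely many connected components. When objects are finite direct sums of simple ones, lemma \ref{lem:schur} shows that the sum of one simple object from each component is a generator, and conversely a generator meets every component. One cannot ask for finitely many simple objects, since $\bS_2$ has one for each Morita class of fusion 1-categories.

Completeness says that functors extend uniquely from an object to the objects onto which it condenses. This is the part of the universal property of the Cauchy completion of \cite{GJF} that concerns finite presemisimple $n$-categories, and corollary \ref{cor:basic} gives equivalent forms of it. That corollary also shows that $\bS_2$ consists of the 2-categories of finite semisimple modules over multifusion 1-categories. These are the compact semisimple 2-categories of \cite{D5}, and, if $\kk$ is algebraically closed, the finite semisimple 2-categories of \cite{DR}.
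\end{Remark}

\section{Descent of Semisimplicity}\label{sec:descent}

\subsection{Existence of Adjoints}

A commutative square whose horizontal sides have right adjoints is \emph{adjointable} if its mate is invertible. We will use corollary 4.7.4.18 of \cite{HA} in the following form.

\begin{enumerate}
\item[(A)] Suppose that a map of diagrams of $\infty$-categories consists of left adjoints and has adjointable naturality squares. Then its limit is a left adjoint, and the squares formed with the projections are adjointable.
\end{enumerate}

\begin{Lemma}\label{lem:criterion}
Let $U_i:\fH\to\fK_i$ be functors that jointly reflect the invertibility of 2-morphisms, and let $\alpha:x\to y$ be a 1-morphism of $\fH$ such that every $U_i\alpha$ has a right adjoint. Suppose that, for each $z$, the functor $\alpha_*:\fH(z,x)\to\fH(z,y)$ of underlying $\infty$-categories has a right adjoint $\rho_z$, and that the squares comparing $\alpha_*$ with $(U_i\alpha)_*$ are adjointable. Then $\alpha$ has a right adjoint.
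\end{Lemma}
\begin{proof}
Given $\beta:z'\to z$, each $U_i$ carries the mate $\beta^*\rho_z\to\rho_{z'}\beta^*$ to the corresponding mate in $\fK_i$. The latter is invertible, since there the right adjoints are given by composition with $(U_i\alpha)^R$. Hence the former is invertible. Put $r=\rho_y(\Id_y)$, with counit $c:\alpha\circ r\to\Id_y$. Then $r\circ\beta\simeq\rho_z(\beta)$ for every $\beta:z\to y$, compatibly with counits. Thus $c$ exhibits $r_*$ as right adjoint to $\alpha_*$ for all $z$, which means that $\alpha\dashv r$.
\end{proof}

\begin{Proposition}\label{prop:adjoints}
A limit of linear $n$-categories with adjoints has adjoints. If $\fX$ and $\fY$ have adjoints, then so does $\Fun(\fX,\fY)$.
\end{Proposition}
\begin{proof}
We argue by induction on $n$, the case $n=1$ being empty. By (E1) and (E2), the $\Hom$-categories in question are obtained from $(n-1)$-categories with adjoints by forming limits and iterated functor categories. They therefore have adjoints, and it remains to consider a 1-morphism $\alpha$. We construct a right adjoint. Left adjoints are obtained by reversing 2-morphisms.

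In a limit, $\alpha_*$ is the limit of the functors $(\alpha_i)_*$ given by the components of $\alpha$. The naturality squares are adjointable because the transition functors preserve adjunctions. So (A) and lemma \ref{lem:criterion} apply.

Now let $\alpha:F\to G$ be a 1-morphism of $\Fun(\fX,\fY)$, and fix a functor $H$. By (E2), the functor $\alpha_*:\Hom(H,F)\to\Hom(H,G)$ is a limit of functors given by composition with $\alpha_{x_p}$. These have right adjoints, given by composition with $\alpha_{x_p}^R$. The right adjoints visibly commute with all structure maps other than the last cofaces. For a last coface, the mate can be tested on objects by (E2). Its components are whiskerings of the mates
$$F(f)\circ\alpha_x^R\longrightarrow\alpha_{x'}^R\circ G(f)$$
of the naturality constraints of $\alpha$ at 1-morphisms $f:x\to x'$ of $\fX$. Let $f^L$ be a left adjoint of $f$. Passing to left adjoints turns the displayed 2-morphism into the naturality constraint $G(f^L)\circ\alpha_{x'}\to\alpha_x\circ F(f^L)$, which is invertible. So the mate is invertible. We conclude by (A) and lemma \ref{lem:criterion}, applied to the functors $\ev_x$.
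\end{proof}

\begin{Lemma}\label{lem:conservative}
A top-conservative functor whose source has adjoints reflects the invertibility of $j$-morphisms for all $1\leq j\leq n$.
\end{Lemma}
\begin{proof}
A morphism with a right adjoint is invertible if and only if the unit and the counit are. The claim follows by descending induction on $j$.
\end{proof}

\subsection{The Descent Theorem}

We need one result about 1-categories. It rests on the non-vanishing of the global dimension \cite{ENO1}; see section 2.6 of \cite{DSPS} and theorem 6.10 of \cite{KZ1}.

\begin{Theorem}\label{thm:input}
Let $R$ be an algebra in a multifusion 1-category over a field of characteristic zero. If the 1-category of left $R$-modules is semisimple, then the multiplication of $R$ has a section as a map of $R$-$R$-bimodules.
\end{Theorem}

\begin{Theorem}\label{thm:descent}
Let $n\geq 2$, and let $U:\fH\to\fK$ be a top-conservative functor of linear $n$-categories with a left adjoint $L$. Suppose that $\fK$ is locally finite semisimple, that $\fH$ has adjoints, and that the $\Hom$-categories of $\fH$ are complete. Then:
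\begin{enumerate}
\item $\fH$ is locally finite semisimple.
\item The counit $LUx\to x$ is dominant for every object $x$.
\item If $g$ is a generator of $\fK$, then $Lg$ is a generator of $\fH$.
\end{enumerate}
\end{Theorem}
\begin{proof}
The third claim follows from the second, as $Lg$ condenses onto $LUx$. Fix $x$, put $y=LUx$, and let $\epsilon:y\to x$ be the counit. Choose a right adjoint $r$ of $\epsilon$, with unit $\eta:\Id_y\to r\epsilon$ and counit $c:\epsilon r\to\Id_x$. For any object $z$, the $(n-1)$-category $\fH(y,z)\simeq\fK(Ux,Uz)$ is finite semisimple. Under this equivalence, the action of $U$ on $\Hom$-categories becomes
$$\epsilon^*:\fH(x,z)\to\fH(y,z).$$
This functor is therefore top-conservative. It has the left adjoint $r^*$, and the counit at $\psi$ is $\psi c:\psi\epsilon r\to\psi$.

Suppose that $n\geq 3$ and that the theorem holds for $n-1$. It then applies to $\epsilon^*$, and shows that $\fH(x,z)$ is locally finite semisimple and has a generator. As $\fH(x,z)$ is complete and has adjoints, it is finite semisimple. Taking $z=x$, the counit at $\Id_x$ is $c$, which is thus dominant. By definition, $\epsilon$ is then dominant.

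It remains to treat $n=2$. We write composition of 1-morphisms and whiskering by juxtaposition, and reserve $\circ$ for composition of 2-morphisms.

\medskip\noindent\textbf{Step 1: The monad $R=r\epsilon$ is separable.} The monoidal 1-category $\mathcal{C}=\fH(y,y)$ is finite semisimple, and it is rigid because $\fH$ has adjoints. So it is multifusion, and $R$ is an algebra in $\mathcal{C}$ with multiplication $\mu=rc\epsilon$. Let $\mathcal{M}$ be the full subcategory of $\fH(y,x)$ on the summands of objects $\epsilon\varphi$ with $\varphi$ in $\mathcal{C}$. It is semisimple. The functor $\mathcal{M}\to\mathcal{C}$ given by $m\mapsto rm$ is right adjoint to $\varphi\mapsto\epsilon\varphi$. It is exact, and by adjunction it kills no non-zero object. It is therefore monadic, so that $\mathcal{M}$ is the 1-category of left $R$-modules in $\mathcal{C}$, as in \cite{O}. By theorem \ref{thm:input}, $\mu$ has a bimodule section $\sigma:R\to RR$. Setting $s=\sigma\circ\eta$, we have
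\begin{equation}\label{eqn:s}
\mu\circ s=\eta,\qquad (R\mu)\circ(sR)=\sigma=(\mu R)\circ(Rs).
\end{equation}

\noindent\textbf{Step 2: The counit $c$ has a section.} Put $E=\epsilon r$, and define
$$a=c\epsilon:\epsilon R\to\epsilon,\qquad j=(aR)\circ(\epsilon s):\epsilon\to\epsilon R,\qquad t=(cEc)\circ(\epsilon s r):E\to E.$$
The 2-morphism $a$ is a right action of $R$ on $\epsilon$. Using (\ref{eqn:s}), we get
$$a\circ j=a\circ(\epsilon\mu)\circ(\epsilon s)=a\circ(\epsilon\eta)=\Id_\epsilon,$$
and
\begin{align*}
t\epsilon&=(aR)\circ(\epsilon R\mu)\circ(\epsilon sR)=(aR)\circ(\epsilon\mu R)\circ(\epsilon Rs)\\
&=(aR)\circ(aRR)\circ(\epsilon Rs)=j\circ a.
\end{align*}
Thus $t\epsilon$ is an idempotent, and $a$ maps its image isomorphically onto $\epsilon$. The algebra $\End(E)\cong\Hom(\epsilon,E\epsilon)$ is finite dimensional, and idempotents lift along surjections of finite dimensional algebras. Hence there is an idempotent $t'$ of $E$ with $t'\epsilon=j\circ a$. Let $\iota:Q\to E$ be its image, which exists as $\fH(x,x)$ is complete. Then $(c\circ\iota)\epsilon=a\circ(\iota\epsilon)$ is invertible. Since $\epsilon^*$ is conservative, $c\circ\iota$ is invertible. So $c$ has a section $\nu$, and $\epsilon$ is dominant.

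\medskip\noindent\textbf{Step 3: The 1-category $\fH(x,z)$ is finite semisimple.} For $\psi,\psi'$ in $\fH(x,z)$, define
$$\Pi:\Hom(\psi\epsilon,\psi'\epsilon)\to\Hom(\psi,\psi'),\qquad\Pi(\xi)=(\psi'c)\circ(\xi r)\circ(\psi\nu).$$
By the interchange law, $\Pi(\theta\epsilon)=\theta$ and $\Pi(\theta'\epsilon\circ\xi\circ\theta\epsilon)=\theta'\circ\Pi(\xi)\circ\theta$. The first identity shows that $\Hom(\psi,\psi')$ is finite dimensional. Given $\theta$ in $\End(\psi)$, semisimplicity of $\fH(y,z)$ provides $\xi$ with $\theta\epsilon\circ\xi\circ\theta\epsilon=\theta\epsilon$, and then $\theta\circ\Pi(\xi)\circ\theta=\theta$. So $\End(\psi)$ is a finite dimensional von Neumann regular algebra, that is, a semisimple one. As $\fH(x,z)$ is complete, it is semisimple. Finally, $\psi$ is a summand of $\psi\epsilon r$. Every simple object is therefore a summand of $\varphi r$ for one of the finitely many simple objects $\varphi$ of $\fH(y,z)$.
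\end{proof}

\section{The Higher Category of Finite Semisimple $n$-Categories}\label{sec:S}

\subsection{Functor $n$-Categories}

For a linear $n$-category $\fA$, we put
$$D\fA=\Fun(\fA,\bS_{n-1}),\qquad\widehat{\fA}=D(\fA^{op}),\qquad\one_n=DD(\rB^n\kk).$$
Evaluation gives a functor $\delta_\fA:\fA\to DD\fA$.

\begin{Theorem}\label{thm:main}
For every $n\geq 1$, the following hold.
\begin{enumerate}[label=(\alph*)]
\item The $n$-category $\bS_{n-1}$ is finite semisimple.
\item If $\fX$ is finite presemisimple, then the Yoneda embedding $\fX\to\widehat{\fX}$ is a dense inclusion into a finite semisimple $n$-category. It is an equivalence if and only if $\fX$ is finite semisimple.
\item If $\fX$ is finite presemisimple and $\fY$ is finite semisimple, then $\Fun(\fX,\fY)$ is finite semisimple. If $n\geq 2$ and $g$ is a generator of $\fX$, then $\ev_g$ reflects the invertibility of morphisms of every level.
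\item If $D\fA$ is finite semisimple, then $\Fun(DD\fA,\fY)\to\Fun(\fA,\fY)$ is an equivalence for every finite semisimple $\fY$.
\item The $(n+1)$-category $\bS_n$ is finite presemisimple, with generator $\one_n$.
\end{enumerate}
\end{Theorem}
\begin{proof}
We use induction on $n$. Finite semisimple 1-categories are the 1-categories of finite dimensional modules over finite dimensional semisimple algebras, and functors between them are given by bimodules. Such algebras are separable in characteristic zero, so (a), (b), and (c) hold for $n=1$. Steps 4 and 5 below derive (d) and (e) from these for all $n\geq 1$.

Let $n\geq 2$, and write $\bS=\bS_{n-1}$ and $\one=\one_{n-1}$. By the inductive hypothesis, $\bS$ is finite presemisimple with generator $\one$, and $\Fun(\one,K)\simeq K$ naturally for $K$ in $\bS$. Moreover, $\bS$ has tensors by its own objects. Indeed, $D(K\otimes K')\simeq\Fun(K,DK')$ is finite semisimple by (a) and (c), so that $K\odot K'=DD(K\otimes K')$ by (d).

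\medskip\noindent\textbf{Step 1: Functor categories are finite presemisimple.} Let $\fX$ and $\fY$ be finite presemisimple, with generators $g$ and $h$, and suppose that $\fY$ has tensors by the objects of $\bS$. We apply theorem \ref{thm:descent} to
$$\ev_g:\Fun(\fX,\fY)\to\fY.$$
The source has adjoints by proposition \ref{prop:adjoints}. Its $\Hom$-categories are complete by (E2) and lemma \ref{lem:closure}. A left adjoint $L$ exists by (E3). The functor
$$\fX\to\Fun(\Fun(\fX,\fY),\fY),\qquad x\mapsto\ev_x,$$
preserves condensations, so $\ev_g$ condenses onto every $\ev_x$. By lemma \ref{lem:invert}, an $n$-morphism inverted by $\ev_g$ is inverted by every $\ev_x$, and is thus invertible. So $\ev_g$ is top-conservative. It follows that $\Fun(\fX,\fY)$ is finite presemisimple with generator $Lh$. By lemma \ref{lem:conservative}, $\ev_g$ is conservative at every level.

In particular, $\widehat{\fX}$ is finite presemisimple. Its generator $L\one$ corepresents $M\mapsto\Fun(\one,M(g))\simeq M(g)$, and so is equivalent to $\fX(-,g)$. Hence the Yoneda embedding is a dense inclusion.

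\medskip\noindent\textbf{Step 2: Proof of (a).} We must show that $\bS$ is complete. Let $i:\fX\to\fX'$ be a dense inclusion. For $F:\fX\to\bS$, the values $\Hom(\fX'(x',i-),F)$ of its right Kan extension are $\Hom$-categories of $\Fun(\fX,\bS)$. They lie in $\bS$ by step 1. By (E3), the restriction functor $i^*:\Fun(\fX',\bS)\to\Fun(\fX,\bS)$ therefore has a fully faithful right adjoint. Since the image of $i$ contains a generator, step 1 also shows that $i^*$ is conservative. So $i^*$ is an equivalence.

\medskip\noindent\textbf{Step 3: Proof of (b) and (c).} By step 2 and lemma \ref{lem:closure}, $\widehat{\fX}$ is complete, hence finite semisimple. If $\fX$ is also complete, then the Yoneda embedding induces equivalences on functors into both $\fX$ and $\widehat{\fX}$, so it is an equivalence. This proves (b).

If $\fY$ is finite semisimple, then (b) applied to $\fY^{op}$ shows that every functor $\fY\to\bS$ is corepresentable. This applies to $\Fun(K,\fY(y,-))$ for $K$ in $\bS$, so $\fY$ has tensors by the objects of $\bS$. Now (c) follows from step 1 and lemma \ref{lem:closure}.

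\medskip\noindent\textbf{Step 4: Proof of (d).} Let $\fY$ be finite semisimple. By (b), we have $\fY^{op}\simeq D\fY$, and the composite $\fY\to DD\fY\simeq D(\fY^{op})$ is the Yoneda embedding. So $\delta_\fY$ is an equivalence. Consequently,
$$\Fun(\fA,\fY)\simeq\Fun(\fA,DD\fY)\simeq\Fun(D\fY,D\fA),$$
naturally in $\fA$. It is thus enough to see that $D(\delta_\fA):DDD\fA\to D\fA$ is an equivalence. It is a left inverse of $\delta_{D\fA}$, which is an equivalence because $D\fA$ is finite semisimple.

\medskip\noindent\textbf{Step 5: Proof of (e).} By (c), $\bS_n$ is locally finite semisimple. Let $F:\fX\to\fY$ be one of its 1-morphisms. Each $\fY(F-,y)$ is representable by (b), so $F$ has a right adjoint. Applying this to $F^{op}$ gives a left adjoint.

As $D(\rB^n\kk)=\bS_{n-1}$, we have that $\one_n$ is finite semisimple, and (d) gives $\Fun(\one_n,\fX)\simeq\fX$. Let $n\geq 2$, and let $f:\one_n\to\fX$ correspond to a generator $g$ of $\fX$. Then $f^*:\Fun(\fX,\fX)\to\Fun(\one_n,\fX)$ is identified with $\ev_g$, and is therefore top-conservative. It has the left adjoint $(f^R)^*$. By theorem \ref{thm:descent}, the counit $f\circ f^R\to\Id_\fX$ is dominant, and hence so is $f$. For $n=1$, write $\fX$ as the 1-category of modules over a separable algebra. The free module functor $\one_1\to\fX$ is then dominant by separability. In both cases, $\one_n$ is a generator.

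Finally, for $n\geq 2$, we have $\fX\simeq\widehat{\fX}\simeq\Fun((\rB\End(g))^{op},\bS_{n-1})$ by (a) and (b). So $\bS_n$ is essentially small, and the induction can continue.
\end{proof}

For a multifusion $n$-category $\fC$, we write $\Mod(\fC)=\widehat{\rB\fC}$. This is the $(n+1)$-category of finite semisimple right $\fC$-module $n$-categories.

\begin{Corollary}\label{cor:basic}
Let $n\geq 2$, and let $\fX$ be a finite presemisimple $n$-category.
\begin{enumerate}
\item $\fX$ is complete if and only if every dense inclusion $\fX\to\fX'$ is an equivalence.
\item If $\fX$ is complete, then $\fX\simeq\Mod(\End(g))$ for every generator $g$.
\item If $\fX$ is complete, then it has finite direct sums.
\end{enumerate}
\end{Corollary}
\begin{proof}
A dense inclusion induces an equivalence $\widehat{\fX'}\simeq\widehat{\fX}$, so the first two claims follow from theorem \ref{thm:main}(b). For the third, $\bS_{n-1}$ is closed under finite products, so $\fX\simeq\widehat{\fX}$ has finite products. By induction, its $\Hom$-categories have finite direct sums. Composition preserves these, since functors in $\bS_{n-1}$ have both adjoints. As in an additive 1-category, finite products in $\fX$ are then also coproducts.
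\end{proof}

\subsection{Duals}

\begin{Theorem}\label{thm:duals}
For every $n\geq 1$, the $(n+1)$-category $\bS_n$ is symmetric monoidal, with product $\fX\boxtimes\fY=DD(\fX\otimes\fY)$ and unit $\one_n\simeq\bS_{n-1}$. The monoidal functor
$$\Lambda:\bS_n\to\Fun(\bS_n,\bS_n),\qquad\fX\mapsto\fX\boxtimes-,$$
is an equivalence, and every object of $\bS_n$ is fully dualizable.
\end{Theorem}
\begin{proof}
Let $\mathbf{A}_n$ be the full sub-$\infty$-category of $\Lin_n$ on those $\fA$ for which $\Fun(\fA,-)$ preserves finite semisimplicity. It contains the unit, is closed under $\otimes$, and contains all finite presemisimple $n$-categories. By theorem \ref{thm:main}(d), the functor $DD$ is left adjoint to the inclusion of $\bS_n$ in $\mathbf{A}_n$. As $\bS_n$ is closed under $\Fun(\fA,-)$ for $\fA$ in $\mathbf{A}_n$, this localization is compatible with $\otimes$. By proposition 2.2.1.9 of \cite{HA}, the underlying $\infty$-category of $\bS_n$ has a symmetric monoidal structure for which $DD$ is symmetric monoidal and the inclusion is lax symmetric monoidal. It is closed, with internal $\Hom$ given by $\Fun$. By (E5), $\bS_n$ is a symmetric monoidal linear $(n+1)$-category. Its unit is
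$$\one_n=D(\bS_{n-1})\simeq\bS_{n-1}^{op}\simeq\bS_{n-1},$$
where the last equivalence is duality, that is, the functor $D$ one level down.

We now use theorem \ref{thm:main} for $n+1$. Evaluation $\Fun(\bS_n,\bS_n)\to\bS_n$ at the generator $\one_n$ is conservative. By (E3), it has a left adjoint whose unit $\fX\to\Fun(\one_n,\one_n)\odot\fX\simeq\one_n\boxtimes\fX$ is invertible. So evaluation is an equivalence, and hence so is its section $\Lambda$. Every endofunctor of $\bS_n$ has both adjoints, so every object of $\bS_n$ has a dual. Since $\bS_n$ also has adjoints at every level, all of its objects are fully dualizable.
\end{proof}

\begin{Remark}
By corollary \ref{cor:basic}, we have $\bS_n\simeq\Mod(\bS_{n-1})$. So $\bS_n$ is obtained from $\kk$ by repeatedly delooping and completing, which is how the higher category of separable $n$-categories is described in \cite{GJF} and \cite{KZ2}.
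\end{Remark}

\section{Separability}\label{sec:separable}

\subsection{Rigid Algebras}

Let $n\geq 2$, and let $A$ be an algebra in a monoidal linear $n$-category $\fC$, with multiplication $m:A\Box A\to A$. We write $\Mod_\fC(A)$ and $\Bimod_\fC(A)$ for the Eilenberg--Moore objects of the monads $-\Box A$ and $A\Box-\Box A$ on $\fC$.

\begin{Definition}
The algebra $A$ is \emph{rigid} if $m$ has a right adjoint in $\Bimod_\fC(A)$. It is \emph{separable} if $m$ is dominant in $\Bimod_\fC(A)$.
\end{Definition}

\noindent For $n=2$, these are the definitions of \cite{G} and \cite{JFR} that are used in \cite{D9}. In general, separability provides a condensation of bimodules from $A\Box A$ onto $A$.

We will use the following result from section 2 of \cite{D7}: if $A$ is a rigid algebra in a monoidal 2-category with left and right adjoints for 1-morphisms, then the 2-categories of $A$-modules and of $A$-$A$-bimodules have left and right adjoints.

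\begin{Theorem}\label{thm:rigid}
Let $n\geq 2$, and let $A$ be a rigid algebra in a monoidal finite semisimple $n$-category $\fC$. Then $A$ is separable, and both $\Mod_\fC(A)$ and $\Bimod_\fC(A)$ are finite semisimple.
\end{Theorem}
\begin{proof}
Let $T$ be either of the two monads. By (E4), lemma \ref{lem:closure}, and proposition \ref{prop:adjoints}, the $n$-category $\fC^T$ is complete and its $\Hom$-categories have adjoints.

Let $\alpha:N\to N'$ be a 1-morphism of $\fC^T$, write $a$ and $a'$ for the two actions, and let $\alpha^R$ be a right adjoint in $\fC$. The algebra $A$ is rigid in the homotopy 2-category of $\fC$. By the result just recalled, the adjunction $\alpha\dashv\alpha^R$ lifts to modules in that 2-category. This means that the mate
$$a\circ T(\alpha^R)\to\alpha^R\circ a'$$
is invertible. For any $M$, the functor $\alpha_*$ is the totalization of the functors $\fC(T^pM,N)\to\fC(T^pM,N')$, which have right adjoints $(\alpha^R)_*$. These commute with the cofaces $\varphi\mapsto a\circ T\varphi$ because the above mate is invertible. They commute with the other structure maps, which are precompositions. By (A) and lemma \ref{lem:criterion}, $\alpha$ has a right adjoint in $\fC^T$. The same argument with 2-morphisms reversed gives a left adjoint.

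Theorem \ref{thm:descent} now applies to the forgetful functor, and shows that $\fC^T$ is finite semisimple. It also shows that the counit $A\Box A\Box A\to A$ is dominant in $\Bimod_\fC(A)$. This counit is $m\circ(m\Box\Id_A)$, so $m$ is dominant by lemma \ref{lem:factor}.
\end{proof}

\subsection{Fusion $n$-Categories}

A multifusion $n$-category $\fC$ is an algebra in the monoidal $(n+1)$-category $\bS_n$. Following the pattern of \cite{DSPS} and \cite{D9}, we make the following definitions.

\begin{Definition}
We say that $\fC$ is \emph{separable} if it is a separable algebra in $\bS_n$. Its \emph{Drinfeld center} $\mathscr{Z}(\fC)$ is the monoidal $n$-category of $\fC$-$\fC$-bimodule endofunctors of $\fC$. We say that $\fC$ and $\fD$ are \emph{Morita equivalent} if $\Mod(\fC)\simeq\Mod(\fD)$.
\end{Definition}

\noindent Thus, if $\fC$ is separable, then $\fC\boxtimes\fC$ condenses onto $\fC$ as a bimodule. This is the condition that arises in the proof of theorem 1 of \cite{JF}; compare remark 5.2.4 of \cite{D9}.

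By corollary \ref{cor:basic}, every object of $\bS_{n+1}$ is of the form $\Mod(\fC)$. Furthermore,
\begin{equation}\label{eqn:bimod}
\Fun(\Mod(\fC),\Mod(\fD))\simeq\Fun\big(\rB\fC,\Fun((\rB\fD)^{op},\bS_n)\big)
\end{equation}
is the $(n+1)$-category of finite semisimple $\fC$-$\fD$-bimodule $n$-categories. So $\bS_{n+1}$ is a symmetric monoidal Morita $(n+2)$-category of multifusion $n$-categories.

\begin{Remark}\label{rem:Morita}
Let $\fC$ be fusion. Every non-zero object of $\Mod(\fC)$ has a non-zero 1-morphism to the simple generator $\fC$, and so is a generator by lemma \ref{lem:schur}. The fusion $n$-categories that are Morita equivalent to $\fC$ are therefore exactly the $\End(M)$ with $M$ a simple object of $\Mod(\fC)$. For $n=2$, this is the notion of Morita equivalence of \cite{D8} and \cite{D9}.
\end{Remark}

\begin{Theorem}\label{thm:fusion}
Let $n\geq 1$, and let $\fC$ be a multifusion $n$-category.
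\begin{enumerate}
\item $\fC$ is separable.
\item $\mathscr{Z}(\fC)$ is a braided multifusion $n$-category, which depends only on the Morita equivalence class of $\fC$.
\item $\Mod(\fC)$ is a fully dualizable object of the $(n+2)$-category $\bS_{n+1}$.
\end{enumerate}
\end{Theorem}
\begin{proof}
By (\ref{eqn:bimod}), we have $\Bimod_{\bS_n}(\fC)\simeq\Fun(\Mod(\fC),\Mod(\fC))$, and the bimodule $\fC$ corresponds to the identity functor. This $(n+1)$-category is finite semisimple by theorem \ref{thm:main}. In particular it has adjoints, so $\fC$ is a rigid algebra in $\bS_n$, and theorem \ref{thm:rigid} shows that it is separable. It also follows that $\mathscr{Z}(\fC)\simeq\End(\Id_{\Mod(\fC)})$ is finite semisimple and rigid. This description provides the braiding, and depends only on $\Mod(\fC)$. The last claim is theorem \ref{thm:duals}.
\end{proof}

\begin{Remark}
Through the cobordism hypothesis \cite{L}, every multifusion $n$-category in characteristic zero determines a framed fully extended field theory of dimension $n+2$ with values in $\bS_{n+1}$.
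\end{Remark}

\section{The Failure of Morita Connectedness}\label{sec:counter}

In this section, $\kk$ is algebraically closed. For a braided fusion 1-category $\mathcal{B}$, we regard $\Mod(\mathcal{B})$ as a connected fusion 2-category.

\subsection{A Witt Class of Order Two}

\begin{Lemma}\label{lem:product}
For fusion 2-categories $\fC$ and $\fD$, we have $\Mod(\fC)\boxtimes\Mod(\fD)\simeq\Mod(\fC\boxtimes\fD)$.
\end{Lemma}
\begin{proof}
By its universal property, $\fC\boxtimes\fD$ is the 2-Deligne tensor product, which is a fusion 2-category \cite{D3}. Now $\Mod(\fC)$ is the reflection of $\rB\fC$ into $\bS_3$, and this reflection is symmetric monoidal. So the left-hand side is the reflection of $\rB\fC\otimes\rB\fD=\rB(\fC\otimes\fD)$. Changing its enrichment along the localization $\mathbf{A}_2\to\bS_2$ gives $\rB(\fC\boxtimes\fD)$. By (E5), this does not change the space of functors to any locally finite semisimple 3-category, and so does not change the reflection.
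\end{proof}

Let $\zeta$ be a primitive fifth root of unity, and let $\mathcal{A}$ be the pointed braided fusion 1-category attached to the quadratic form $q(a)=\zeta^{a^2}$ on $\mathbb{Z}/5$. It is non-degenerate. Since $q(2a)=q(a)^{-1}$, we have $\mathcal{A}\simeq\mathcal{A}^{rev}$, and hence $\mathcal{A}\boxtimes\mathcal{A}\simeq\mathcal{Z}(\mathcal{A})$. We put
$$\fP=\Mod(\Mod(\mathcal{A})),$$
which is an object of $\bS_3$.

We need two results from \cite{D9}. By its theorem 4.2.2, every fusion 2-category is Morita equivalent to some $\Mod(\mathcal{B})$. By its theorem 3.1.4 and lemma 3.1.2, $\Mod(\mathcal{B}_1)$ and $\Mod(\mathcal{B}_2)$ are Morita equivalent if and only if the symmetric centers of $\mathcal{B}_1$ and $\mathcal{B}_2$ can be identified with one symmetric fusion 1-category $\mathcal{E}$ in such a way that their classes in the Witt group $\mathcal{W}(\mathcal{E})$ of \cite{DNO} agree.

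\begin{Proposition}\label{prop:free}
We have $\fP\boxtimes\fP\simeq\one_3$. There is no fusion 2-category $\fC$ with $\fP\boxtimes\Mod(\fC)\simeq\Mod(\fC)$.
\end{Proposition}
\begin{proof}
The fusion 2-category $\Mod(\mathcal{A})\boxtimes\Mod(\mathcal{A})\simeq\Mod(\mathcal{Z}(\mathcal{A}))$ is Morita equivalent to $\mathbf{2Vect}=\bS_1$. As $\Mod(\bS_1)\simeq\one_3$, the first claim follows from lemma \ref{lem:product}.

Suppose that $\fC$ exists. We may take $\fC=\Mod(\mathcal{B})$, and then $\Mod(\mathcal{A}\boxtimes\mathcal{B})$ is Morita equivalent to $\Mod(\mathcal{B})$. So $\mathcal{A}\boxtimes\mathcal{B}$ and $\mathcal{B}$ have the same class in $\mathcal{W}(\mathcal{E})$, for some identifications of their symmetric centers with $\mathcal{E}$. Base change along a super fiber functor defines a homomorphism $\mathcal{W}(\mathcal{E})\to\mathcal{W}(\mathbf{SVect})$, by remark 5.8 of \cite{DNO}. Super fiber functors exist and are unique up to isomorphism \cite{De}, so the base change $\mathcal{B}_0$ of $\mathcal{B}$ does not depend on the identification. The base change of $\mathcal{A}\boxtimes\mathcal{B}$ is likewise $\mathcal{A}\boxtimes\mathcal{B}_0$. Cancelling the class of $\mathcal{B}_0$, we find that $\mathcal{A}\boxtimes\mathbf{SVect}$ is trivial in $\mathcal{W}(\mathbf{SVect})$.

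Connected \'etale algebras in a pointed braided fusion 1-category are supported on isotropic subgroups. The quadratic form $(a,e)\mapsto(-1)^e\zeta^{a^2}$ on $\mathbb{Z}/5\times\mathbb{Z}/2$ has no non-zero isotropic element, so $\mathcal{A}\boxtimes\mathbf{SVect}$ is completely anisotropic. By theorem 5.5 of \cite{DNO}, each class has a unique completely anisotropic representative. For the trivial class this is $\mathbf{SVect}$, a contradiction.
\end{proof}

\begin{Lemma}\label{lem:action}
There is an action of $\mathbb{Z}/2$ on the linear 4-category $\bS_3$ in which the generator acts by $\fP\boxtimes-$.
\end{Lemma}
\begin{proof}
Let $\Pic(\bS_j)$ be the space of invertible objects of $\bS_j$. For $j\geq 1$, theorem \ref{thm:duals} gives $\Omega\Pic(\bS_j)\simeq\mathrm{Aut}(\bS_{j-1})\simeq\Pic(\bS_{j-1})$, the last equivalence being classical for $j=1$. We have $\Pic(\bS_0)\simeq\rB\kk^\times$. The space $\Pic(\bS_1)$ is connected, as an invertible finite semisimple 1-category has one simple object.

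The space $\Pic(\bS_2)$ is connected as well. Indeed, any object of $\bS_2$ is $\Mod(\mathcal{C})$ with $\mathcal{C}$ a direct sum of fusion 1-categories. If it is invertible, then $\mathcal{Z}(\mathcal{C})\simeq\End(\Id_{\Mod(\mathcal{C})})\simeq\mathbf{Vect}$. So $\mathcal{C}$ is fusion, and the formula $\mathrm{FPdim}\,\mathcal{Z}(\mathcal{C})=(\mathrm{FPdim}\,\mathcal{C})^2$ of \cite{ENO1} forces $\mathcal{C}\simeq\mathbf{Vect}$.

Consequently, the only non-zero homotopy groups of the infinite loop space $\rB\Pic(\bS_3)$ are $\pi_1$ and $\pi_5=\kk^\times$. By proposition \ref{prop:free}, $\fP$ defines a homomorphism $\mathbb{Z}/2\to\pi_1$. The only obstruction to realizing it by a map $\rB\mathbb{Z}/2\to\rB\Pic(\bS_3)$ lies in
$$H^6(\mathbb{Z}/2;\kk^\times)\cong\kk^\times/(\kk^\times)^2=0.$$
Composing such a map with $\Lambda$ gives the action.
\end{proof}

\subsection{The Counterexample}

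\begin{Construction}\label{con:counter}
Let $\fH$ be the limit over $\rB\mathbb{Z}/2$ of the action of lemma \ref{lem:action}, and let $U:\fH\to\bS_3$ be the projection. It is conservative by (E1). The 4-category $\fH$ is complete and has adjoints, by lemma \ref{lem:closure} and proposition \ref{prop:adjoints}. As $\bS_3$ has finite direct sums, $U$ has a left adjoint $L$, given by induction from the trivial subgroup, with
$$UL(\fN)\simeq\fN\oplus(\fP\boxtimes\fN).$$
By theorem \ref{thm:descent}, $\fH$ is finite semisimple with generator $L\one_3$. We define the multifusion 3-category
$$\fC_{\mathcal{A}}=\End_\fH(L\one_3).$$
Its underlying 3-category is $\Fun(\one_3,\one_3\oplus\fP)\simeq\bS_2\oplus\fP$, and its unit is the simple object $(\one_2,0)$. So $\fC_{\mathcal{A}}$ is a fusion 3-category. By corollary \ref{cor:basic}, we have $\Mod(\fC_{\mathcal{A}})\simeq\fH$.
\end{Construction}

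\begin{Theorem}\label{thm:counter}
The fusion 3-category $\fC_{\mathcal{A}}$ is not Morita equivalent to any connected fusion 3-category.
\end{Theorem}
\begin{proof}
By remark \ref{rem:Morita}, we must show that $\End_\fH(x)$ is not connected for any simple object $x$ of $\fH$. Put $\fM=Ux$. The fixed point structure on $x$ includes an equivalence $\phi:\fP\boxtimes\fM\simeq\fM$.

By corollary \ref{cor:basic}, $\fM$ is the 3-category of modules over a multifusion 2-category. Every multifusion 2-category is Morita equivalent to a finite direct sum of fusion 2-categories (see \cite{D8} and the proof of corollary 5.1.2 of \cite{D9}). Therefore
$$\fM\simeq\fM_1\oplus\dots\oplus\fM_r,\qquad\fM_i=\Mod(\fC_i),$$
with each $\fC_i$ fusion. The summands are intrinsic to $\fM$, since two simple objects lie in the same one exactly when there is a non-zero 1-morphism between them. By lemma \ref{lem:product}, $\bigoplus_i\fP\boxtimes\fM_i$ is a decomposition of the same kind. So $\phi$ restricts to equivalences $\fP\boxtimes\fM_i\simeq\fM_{\pi(i)}$ for some permutation $\pi$.

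The fixed point structure identifies $\phi\circ(\fP\boxtimes\phi)$ with the equivalence induced by $\fP\boxtimes\fP\simeq\one_3$. Hence $\pi^2=1$. By proposition \ref{prop:free}, $\pi$ has no fixed point. Let $\fN$ be the direct sum of one $\fM_i$ from each orbit. The inclusion $\fN\to Ux$ corresponds to a 1-morphism $L\fN\to x$, whose image under $U$ is the equivalence $\fN\oplus(\fP\boxtimes\fN)\simeq\fM$. So $x\simeq L\fN$, and in particular $\fN$ is non-zero. We obtain an equivalence of 3-categories
$$\End_\fH(x)\simeq\Fun(\fN,\fN)\oplus\Fun(\fN,\fP\boxtimes\fN).$$
Both summands are non-zero. For the second, $\bS_3$ has the simple generator $\one_3$, so that $\fN$ is also a generator by lemma \ref{lem:schur}, and condenses onto the non-zero object $\fP\boxtimes\fN$. A generator of the direct sum has a non-zero component in each summand, and hence is not simple. Thus $\End_\fH(x)$ is not connected.
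\end{proof}

\end{document}
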